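\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{cdt}[thm]{Condition}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\cV{\mathcal V}
\def\cK{\mathcal K}
\def\cH{\mathcal H}
\def\cF{\mathcal F}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\epsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\om{\omega}
\def\Om{\Omega}
\def\ls{\lesssim}
\def\ut{\widetilde u}
\DeclareMathOperator{\gr}{Graph}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\spt}{Spt}
\DeclareMathOperator{\tr}{tr}

\title{Gluing along a Clean Intersection in Special Lagrangian Geometry and its Surjectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
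\begin{document}
\maketitle

\textbf{Abstract.}
Imagi \cite{I}, following Donaldson \cite{D}, determined a neighbourhood of a special Lagrangian $3$-fold with one isolated singular point in the space of all special Lagrangian varifolds. We do this for a class of {\it non-isolated} singularities, in every dimension $m\ge3$ and with singular set of any dimension from $1$ to $m-2$.

Let $X$ be a compact immersed special Lagrangian with a clean, connected double locus. We smooth $X$ by gluing in a family of necks along that locus. If the domain of the immersion has $b_1=0$ we prove that every nearby special Lagrangian varifold arises in this way, so that a neighbourhood of $X$ is a point, a half-interval, an interval or a disc. The result applies to the Ricci-flat metric on the Fermat quintic.

\section{Introduction}\label{intro}
In short, we shall construct smoothings of a special Lagrangian whose singular set has positive dimension, and show that nothing else lies nearby. We first recall the problem.

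Let $(M,\om,J,\Om)$ be a compact Calabi--Yau, or almost Calabi--Yau, manifold of complex dimension $m\ge3$. Let $\cV$ be the space of special Lagrangian integral cycles\footnote{One may equally well speak of varifolds; the two topologies agree \cite[\S2]{I}.} in $M$. In each homology class $\cV$ is compact, and it contains McLean's moduli spaces \cite{M} of non-singular special Lagrangians. To use $\cV$ as Donaldson \cite{D} used instantons one has to know it near its singular elements. Imagi \cite{I} showed that, near a $3$-fold with one Harvey--Lawson singular point, $\cV$ is accounted for by the deformation and gluing theory of Joyce \cite{J}. He points out two features of a general element of $\cV$ which lie outside that theory: non-isolated singularities, and tangent cones of higher multiplicity. The present paper concerns the first.

Let $L$ be a compact $m$-manifold, $\iota:L\to M$ a special Lagrangian immersion, and $X\in\cV$ its image. We suppose throughout:
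\begin{cdt}\label{clean}
$X$ is connected, and $\iota$ is injective except that it maps two disjoint submanifolds $Z^+,Z^-\subset L$ diffeomorphically onto one compact connected submanifold $Z\subset M$, of dimension $k\ge1$ and with $n:=m-k\ge2$. The two sheets $L_\pm$ of $X$ along $Z$ meet {\it cleanly}, i.e. $TL_+\cap TL_-=TZ$. If $n=2$ then $Z$ is orientable.
\end{cdt}

Transversally to $Z$ at a point $t$ we see two transverse special Lagrangian planes in $\C^n$. Their characteristic angles, taken in $(0,\pi)$, add up to $\nu\pi$ for an integer $\nu$ independent of $t$. The planes have local smoothing models $\La_t(c)$, which are recalled in \S\ref{models}:
\begin{itemize}
\item if $n=2$, the conics $\{\xi\eta=c\}$, $c\in\C\setminus\{0\}$, for a rotated complex structure;
\item if $n\ge3$ and $\nu\in\{1,n-1\}$, the necks of Lawlor \cite{La}, with $c>0$.
\end{itemize}
Inserting these along $Z$ we get a closed manifold $N$, a Lagrangian surgery as in Mak and Wu \cite{MW}. If $n=2$ we call the waist circle of a conic the {\it meridian} of $N$. We define a set $\cK$ of {\it admissible} parameters as follows.
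\begin{itemize}
\item If $n\ge3$ then $\cK=[0,\infty)$ when $L$ is connected and $\nu\in\{1,n-1\}$, and $\cK=\{0\}$ otherwise.
\item If $n=2$ then $\cK$ is the real linear subspace of $\C$ cut out by two conditions: $\re c=0$ when $L$ is disconnected, and $\im c=0$ when the meridian vanishes in $H_1(N;\R)$.
\end{itemize}
Put $\cK_\tau=\{c\in\cK:|c|\le\tau\}$. Our first result is a gluing construction:
\begin{thm}\label{glue}
There exist $\tau>0$ and a continuous injective map $G:\cK_\tau\to\cV$ such that $G(0)=X$ and, for $c\ne0$, $G(c)$ is a compact embedded special Lagrangian submanifold diffeomorphic to $N$.
\end{thm}
Our main result is its surjectivity:
\begin{thm}\label{main}
If $b_1(L)=0$ then $G$ is a homeomorphism of $\cK_\tau$ onto a neighbourhood of $X$ in $\cV$.
\end{thm}
Thus for $b_1(L)=0$ every other element of $\cV$ near $X$ is non-singular, and $X$ is smoothable if and only if $\cK\ne\{0\}$. For $n\ge3$ a smoothable $X$ is a boundary point of a moduli space, as in \cite{I}. For $n=2$ it is an {\it interior} point of an interval or a disc. This case includes all $3$-folds satisfying Condition \ref{clean}.

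Clean intersections are not generic, but they do occur for Ricci-flat metrics with symmetry. Put $d=m+2$ and $\zeta=e^{2\pi i/d}$. Let $M\subset\C P^{m+1}$ be the Fermat hypersurface
\begin{equation}\label{fermat}
z_0^d=z_1^d+\cdots+z_{m+1}^d
\end{equation}
with its Ricci-flat K\"ahler metric. Let $Q_+$ be its real locus, and $Q_-$ the image of $Q_+$ under $(z_1,z_2)\mapsto(\zeta z_1,\zeta^{-1}z_2)$. For $m=3$ these are two of the well-known copies of $\R P^3$ in the quintic \cite{BDLR}, and they meet along a circle.
\begin{thm}\label{ex}
For every $m\ge3$ a neighbourhood of $Q_++Q_-$ in $\cV$ is an interval with $Q_++Q_-$ in its interior. Its other points are embedded special Lagrangian submanifolds homeomorphic to $S^1\times S^{m-1}$.
\end{thm}

We turn to earlier work. For transverse intersections ($k=0$) gluing theorems are due to Butscher \cite{B}, D.~Lee \cite{DL}, Y.-I.~Lee \cite{YL} and Joyce \cite[\S9]{J}. The preprints of Salur \cite{Sa} state a gluing theorem for $3$-folds whose sheets meet {\it orthogonally} along a curve, and apply it to five real loci in a quintic. Theorem \ref{glue} allows all dimensions and angles, and we know of no earlier result like Theorem \ref{main} with $k\ge1$. Cylindrical tangent cones are studied locally by Collins and Li \cite{CL}, Ye \cite{Y} and Y.~Li \cite{Li}. From \cite{CL,I} we take the idea of using moment maps as harmonic functions, and from \cite{I} the final appeal to Hopf's maximum principle. For $n\ge3$ we use the recent classification of cycles asymptotic to two transverse planes \cite{LW,CQZ}, stated as Theorem \ref{LW} below. The case $n=2$ does not depend on it.

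The new difficulty for $k\ge1$ is that a nearby cycle has a local model at {\it each} point of $Z$. A priori the neck may change in size along $Z$, or close up on part of it. We prove that the parameter $c$ is asymptotically constant. This is delicate for $n=2$, where the necks interact logarithmically at all scales between their size $\ep$ and $1$. The key point is that the co-ordinates symplectically dual to $Z$ are almost harmonic on the whole cycle, singular or not. This improves their obvious bound $\ep$ to $\ep^2(\log\ep)^2$. The same estimate gives Theorem \ref{glue} by a continuity method, so we never have to estimate the inverse of a linearized operator.

Our results are local in $\cV$. They say nothing about higher multiplicity. For $b_1(L)>0$ deformations of $\iota$ may destroy the clean intersection, and we then determine only a slice of $\cV$ (Theorem \ref{slice}).

The paper is organized as follows. In \S\ref{prelim} we fix co-ordinates along $Z$, and in \S\ref{models} we classify the local models. The blowing-up analysis is in \S\ref{bu}. Theorems \ref{glue}, \ref{main} and \ref{ex} are proved in \S\ref{pr1}, \S\ref{pr2} and \S\ref{pr3} respectively.

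\section{Calibrated Geometry near a Clean Intersection}\label{prelim}
In this section we collect the facts from geometric measure theory and symplectic geometry which we shall need.

\subsection{Geometric Measure Theory}
Let $\hat g$ be the K\"ahler metric of $M$. There is a positive function $\psi$ such that $\re\Om$ is a calibration for $g=\psi^2\hat g$; see \cite{HL} and \cite[\S2]{I}. On an oriented Lagrangian submanifold we have $\Om=e^{i\theta}\mathrm{vol}_g$. We call $\theta$ the {\it phase}. The mean curvature $H$ with respect to $g$ is bounded by a constant times $|\nabla\theta|$.

We shall use freely the monotonicity formula, the compactness theorem for integral currents and Allard's regularity theorem \cite{A,S}. For Lagrangian cycles with phase tending to $0$, convergence as currents implies convergence of the area measures, and the limit is special Lagrangian. If the mean curvature is bounded then the supports converge too, and the convergence is $C^1$ near any multiplicity-one regular point of the limit.

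For a function $h$ on $M$ we put $\Delta_Th=\di_T\nabla h+H\cdot\nabla h$, using $g$.
\begin{lem}\label{mv}
Let $T$ be an integral $m$-varifold with $|H|\le C_1$ and let $p\in\spt T$. Let $h\ge0$ be smooth on $B_{R_0}(p)$, where $R_0$ is small. Then
\[
h(p)\le C\int_{B_{R_0}(p)}h\,d\|T\|+C\int_0^{R_0}R^{1-m}\int_{B_R(p)}(\Delta_Th)^-\,d\|T\|\,dR
\]
where $C$ depends only on $M,C_1,R_0$, and $(\cdot)^-$ is the negative part.
\end{lem}
\begin{proof}
Put $D=\dist(p,\cdot)$. As in \cite[\S\S17--18]{S} the first variation formula gives, in the sense of distributions,
\[
\frac{d}{dR}\Bigl(e^{CR}R^{-m}\int_{B_R}h\Bigr)\ge e^{CR}R^{-m-1}\int_{B_R}D\,\nabla^TD\cdot\nabla h .
\]
Testing with $(R^2-D^2)_+\nabla h$ shows that the last integral is $\frac12\int_{B_R}(R^2-D^2)\Delta_Th$. We integrate in $R$ and use that the density at $p$ is at least $1$.
\end{proof}

\subsection{Co-ordinates}
Let $P_\pm=TL_\pm/TZ$, with the quotient metrics of $\hat g$. The form $\om$ identifies $P_-$ with $P_+^*$. By a theorem of Po\'zniak \cite{P} a neighbourhood of $Z$ in $M$ is symplectomorphic to a neighbourhood of $Z$ in the cotangent bundle of the total space of $P_+$, in such a way that $L_+$ is the zero-section and $L_-$ is the conormal bundle of $Z$.

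Local co-ordinates $t$ on $Z$ and an orthonormal frame of $P_+$ give co-ordinates $(t,\xi)$ on $P_+$, with dual co-ordinates $(s,\eta)$. Then
\[
L_+=\{s=0,\ \eta=0\},\qquad L_-=\{s=0,\ \xi=0\}.
\]
The function $q=\xi\cdot\eta$ is globally defined near $Z$, and so are the primitives
\[
\la_+=s\cdot dt+\eta\cdot d\xi,\qquad\la_-=\la_+-dq=s\cdot dt-\xi\cdot d\eta
\]
of $\om$. They are the Liouville forms of $T^*P_+$ and $T^*P_-\cong T^*P_+$. Thus we have Weinstein neighbourhoods of $L$ near $Z^\pm$, which we extend to a Weinstein neighbourhood of the immersion $\iota$. A small closed $1$-form $\al$ on part of $L$ then has a Lagrangian graph $\gr\al\subset M$.

Put $L'=L\setminus(Z^+\cup Z^-)$. Choose a smooth $r:L'\to(0,1]$ equal to $|\xi|$ near $Z^+$ and to $|\eta|$ near $Z^-$. Fix $C_0$ with $\dist(\iota(x),Z)\le C_0r(x)/2$. Let $\chi$ be a cut-off function on $L$, supported near $Z^+\cup Z^-$ and equal to $1$ closer to it.

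Adding $\mp\frac12d(\chi q)$ near $Z^\pm$ to the Liouville form of $T^*L$ we get a single primitive $\la$ of $\om$ on a neighbourhood of $X$. Near $Z$ it is $\frac12(\la_++\la_-)$.

Finally put $\di_\psi\al=\psi^{-m}\di(\psi^m\al)$, using $\hat g$ on $L$. Up to sign this is the linearization of the phase \cite{M,J}. So if $\al$ and $\nabla\al$ are small and $\gr\al$ has phase $\theta$, then
\begin{equation}\label{lin}
|\di_\psi\al|\le C\bigl((|\al|+|\nabla\al|)^2+|\theta|\bigr).
\end{equation}

\section{Classification of Local Models}\label{models}
For $t\in Z$ put $E_t=(T_tZ)^\om/T_tZ=P_+\oplus P_-$, with co-ordinates $(\xi,\eta)$. It is isomorphic to the orthogonal complement of $T_tZ\otimes\C$ in $T_tM$. Contracting $\psi^{-m}\Om$ with an orthonormal basis of $T_tZ$ gives a form $\Om_E$, which makes $E_t$ a flat Calabi--Yau space in which $P_\pm$ are special Lagrangian. For $\La\subset E_t$ we write $T_tZ\times\La$ for its preimage in $(T_tZ)^\om=\{s=0\}$. We put $\La_t(0)=P_++P_-$.

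Suppose first $n=2$. The special Lagrangian planes in $E_t$ are the complex lines of another orthogonal complex structure, for which $\om\pm i\im\Om_E$ (with one choice of sign) is complex bilinear \cite{HL}. We may therefore regard $\xi,\eta$ as complex co-ordinates, with $q=\re(\xi\eta)$ and $\om\pm i\im\Om_E=d\eta\wedge d\xi$. For $c\in\C$ we put
\[
\La_t(c)=\{\xi\eta=c\}.
\]
Write $\vartheta_+=\arg\xi$ and $\vartheta_-=\arg\eta$. For $c\ne0$ the conic is the graph over $P_\pm\setminus\{0\}$ of
\begin{equation}\label{conic}
\pm\bigl(\re c\;d\log r-\im c\;d\vartheta_\pm\bigr).
\end{equation}

Suppose next $n\ge3$. Then $P_-=e^{i\phi}P_+$ for a symmetric endomorphism $\phi$ of $P_+$ with eigenvalues in $(0,\pi)$ and $\tr\phi=\nu\pi$. Exchanging the sheets replaces $\nu$ by $n-\nu$, so if $\nu\in\{1,n-1\}$ we arrange that $\nu=1$. For a positive definite symmetric $B$ put
\[
w(y)=\Bigl(\frac{\det(1+By^2)-1}{y^2}\Bigr)^{-1/2},\qquad
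\phi_B(y)=\int_{-\infty}^yB(1+Bv^2)^{-1}w(v)\,dv.
\]
Lawlor \cite{La} shows (see also \cite{IJO}) that
\[
\{e^{i\phi_B(y)}(B^{-1}+y^2)^{1/2}x:\ y\in\R,\ x\in P_+,\ |x|=1\}
\]
is special Lagrangian, and that for $\nu=1$ and $c>0$ there is a unique $B$ with $\phi_B(\infty)=\phi$ and $\frac12\int_\R w=c$. This neck is $\La_t(c)$.

\begin{lem}\label{neck}
For $c\ne0$ the submanifold $\La_t(c)\cong\R\times S^{n-1}$ depends smoothly on $(t,c)$, and $\La_t(\mu^2c)=\mu\La_t(c)$ for $\mu>0$. Moreover:
\begin{itemize}
\item[\rm(a)] its ends are graphs over $P_\pm$ of $1$-forms which are $O(r^{1-n})$, and remain so after applying $\partial_t$ or $r\nabla$ any number of times;
\item[\rm(b)] the integral of $\im\Om_E$ over a chain bounded by $S^{n-1}$ vanishes if and only if $\re c=0$;
\item[\rm(c)] if $n\ge3$ the integral of $\la$ from one end to the other is $\pm c$, with a fixed sign.
\end{itemize}
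\end{lem}
\begin{proof}
For $n=2$ this follows from \eqref{conic} and $\oint\eta\,d\xi=2\pi ic$. For $n\ge3$ the scaling and (a) can be read off the formula. The ellipsoid at $y=0$ lies in a plane of phase $\pi/2$, which gives (b). We have $\la=\pm\frac12w\,dy$ on the neck, which gives (c).

For smoothness we check that $B\mapsto(\phi,c)$ has invertible differential at a diagonal $B$. We have $\partial\phi_i/\partial B_j<0$ for $i\ne j$ and $\sum\phi_i=\pi$, so the matrix $(\partial\phi_i/\partial B_j)$ has rank $n-1$. Its kernel is the direction of re-scaling $B$, along which $c$ is homogeneous of degree $-1$. On the off-diagonal entry $(i,j)$ the differential is multiplication by $\int(1+B_iy^2)^{-1}(1+B_jy^2)^{-1}w\,dy>0$.
\end{proof}

We shall use the following result. For exact embedded submanifolds it is due to Imagi, Joyce and Oliveira dos Santos \cite{IJO}. For cycles it is due to X.~Li and Z.~Wang \cite{LW}; for $2\le\nu\le n-2$ see also Chang, Qiu and Zhang \cite{CQZ}.
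\begin{thm}\label{LW}
Let $n\ge3$. A special Lagrangian integral cycle in $\C^n$, asymptotic at infinity with multiplicity $1$ to two transverse planes, is a translate of the two planes or of a Lawlor neck asymptotic to them.
\end{thm}

\begin{proposition}\label{class}
Let $W$ be a special Lagrangian integral cycle in $T_tM$ supported in $\{s=0\}$. Suppose that, beyond some distance from $T_tZ$, it consists of the multiplicity-one graphs over $T_tL_\pm$ of $1$-forms which are $O(r^{1-n})$. Then $W=T_tZ\times\La_t(c)$ for a unique $c$.
\end{proposition}
\begin{proof}
A Lagrangian plane inside $(T_tZ)^\om$ contains $T_tZ$. So $W$ is a cycle tangent to $T_tZ$ almost everywhere. Hence it is invariant under translation along $T_tZ$, and $W=T_tZ\times W'$ with $W'$ special Lagrangian in $E_t$. For $n\ge3$ we apply Theorem \ref{LW}; the translation is zero by the decay.

For $n=2$ the cycle $W'$ is a complex curve, by King's theorem \cite{K}. Each irreducible component contains one of the two ends, so it is compactified by adding one or two points. The holomorphic function $\xi\eta$ is bounded on it, and so constant. If some constant is non-zero then that component is a conic and uses up both ends. Otherwise $W'=P_++P_-$. (Compare \cite[Lemma 2.4]{Li}.)
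\end{proof}

We end this section with some cohomology. The restriction $H^1(L;\R)\to H^1(L';\R)$ is injective. It is onto if $n\ge3$. If $n=2$ its image consists of the classes which vanish on the small circles around $Z^+$ and $Z^-$.

Suppose that $n=2$ and the meridian is non-zero in $H_1(N;\R)$. Take a class on $N$ which does not vanish on it. On the circle bundle of $P_+$ a multiple of this class is represented, after averaging, by a flat connection form. We use flat frames for that connection. The two circle bundles are glued by $\vartheta_-=-\vartheta_+$, so there is a closed $1$-form $\be$ on $L'$ with
\begin{equation}\label{beta}
\be=\mp d\vartheta_\pm\quad\text{near }Z^\pm.
\end{equation}
In all other cases we put $\be=0$.

We fix a complement $\cH$ to $H^1(L;\R)$ in $H^1(L';\R)$ which contains $[\be]$. So $\cH=0$ if $n\ge3$, and $\cH=H^1(L';\R)$ if $b_1(L)=0$. For $n=2$ we represent $\cH$ linearly by closed forms which near $Z^\pm$ are locally a constant multiple of $d\vartheta_\pm$ plus a $1$-form in $t$. These forms are $O(1/r)$. Their $\di_\psi$ is also $O(1/r)$, because $d\vartheta_\pm$ is co-closed for the metric frozen at a point of $Z^\pm$.

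\section{Analysis of Blowing-up}\label{bu}
In this section we show that a cycle near $X$ has the same local model at all points of $Z$. For use in \S\ref{pr1} we allow the phase to be slightly non-zero.

Let $\de_0>0$ be a small constant depending only on $X\subset M$, to be fixed in \S\ref{decay}. Given $\ep>0$ we put $\ell=\log(1/\ep)$. We put $\rho=r+\ep$ on $L$ and $\rho=\dist(\cdot,Z)+\ep$ on $M$. We consider Lagrangian integral cycles $T$ satisfying:
\begin{cdt}\label{close}
\begin{itemize}
\item[]
\item[(i)] There is a closed $1$-form $\al$ on $\{r\ge\ep\}$ with $|\al|/r+|\nabla\al|\le\de_0$, such that $\gr\al\subset\spt T$ and $T-\gr\al$ is supported within distance $C_0\ep$ of $Z$.
\item[(ii)] $[\al]\in\cH$.
\item[(iii)] $T$ has area at most $C_1$. Either $T\in\cV$, or $T$ is a submanifold whose phase satisfies $|\theta|+\rho|\nabla\theta|\le C_1\ep^n\rho^{1-n}$.
\end{itemize}
\end{cdt}
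We take a sequence $(T_j,\ep_j)$ satisfying this with $\ep_j\to0$ and $C_1$ fixed, and often omit $j$. The constants in $\ls$ and $O(\cdot)$ are independent of $j$, and $o(1)$ is uniform over $Z$.

If $L$ is connected we fix a path in $L$ from $Z^+$ to $Z^-$, with interior in $L'$, whose two ends are radial and lie over the same point of $Z$. A {\it crossing loop} in $T$ is the graph of $\al$ over the part of this path where $r\ge3\ep$, closed up by an arc in $T$ of length $O(\ep)$.

\begin{thm}\label{BU}
After passing to a subsequence there is a constant $c$ such that:
\begin{itemize}
\item[\bf(I)] $|\al|+r|\nabla\al|\ls\ep^nr^{1-n}$;
\item[\bf(II)] whenever $t_j\to t$ in $Z$, the re-scaled cycles $\ep_j^{-1}(T_j-t_j)$ converge to $T_tZ\times\La_t(c)$;
\item[\bf(III)] if $L$ is connected and $c\ne0$, the period of $\la$ along a crossing loop is $2\ep^2\ell(\re c+o(1))$ for $n=2$, and $\pm\ep^2(c+o(1))$ for $n\ge3$;
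\item[\bf(IV)] if $L$ is disconnected, and $L^+$ is the component containing $Z^+$, then $\ep^{-n}\int_{L^+\cap\{r\ge3\ep\}}\al^*\im\Om$ has a limit, which is $0$ if and only if $\re c=0$.
\end{itemize}
\end{thm}
If $c\ne0$ then (II) and Allard's theorem imply that $T_j$ is non-singular and diffeomorphic to $N$ for large $j$.

\subsection{Decay away from the Double Locus}\label{decay}
We prove (I). By (ii) we may write $\al=\be_j+du$, where $\be_j$ is the chosen representative of $[\al]$. For $n\ge3$ we have $\be_j=0$. For $n=2$ the periods of $\al$ around $Z^\pm$ are $O(\ep^2)$ by (i), and they determine $\be_j$. Hence $|\be_j|+r|\nabla\be_j|+|\di_\psi\be_j|\ls\ep^2/r$.

Let $\bar u^\pm(t,R)$ be the mean of $u$ over the sphere $r=R$ around $t\in Z^\pm$. Interpolating between $u$ and $\bar u^\pm(t,3\ep)$ with a cut-off in $3\ep\le r\le4\ep$ we get a function $\ut$ on all of $L$. It equals $u$ for $r\ge4\ep$, equals $\bar u^\pm(t,3\ep)$ for $r\le3\ep$, and has $|d\ut|\ls\ep$ and $|\nabla^2\ut|\ls1$ for $r\le4\ep$. Put $f=\di_\psi d\ut$. Green's formula on each component of $L$ reads
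\begin{equation}\label{green}
\ut(x)=\text{const}-\int\Gamma(x,y)f(y)\,dy .
\end{equation}
Here, with $D=\dist(x,y)$, we have $|\Gamma|\ls D^{2-m}$ and $|\nabla_x\Gamma|\ls D^{1-m}$, and $\Gamma\sim D^{2-m}/((m-2)|S^{m-1}|)$ as $D\to0$. Integrating first along $Z$ we find
\begin{equation}\label{conv}
\int D^{1-m}\rho(y)^{-p}\,dy\ls
\begin{cases}\rho(x)^{1-p}&\text{if }1<p<n,\\ \ep^{n-p}\rho(x)^{1-n}&\text{if }p>n.\end{cases}
\end{equation}

Regard $\theta$ as a given function and differentiate the equation $\im\Om=\tan\theta\,\re\Om$ for $\gr\al$. The components of $\al$ then satisfy a linear second-order equation whose coefficients are close to those of the Laplacian. Its right-hand side is $O(|\al|+|\nabla\al|+|\theta|+|\nabla\theta|)$. For $\de_0$ small the interior $W^{2,p}$ estimates \cite[Chapter 9]{GT} give, for $r\ge2\ep$,
\begin{equation}\label{ell}
r|\nabla\al|+r^{3/2}[\nabla\al]_{1/2}\le C\sup|\al|+O(\ep^nr^{2-n}).
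\end{equation}
The H\"older semi-norm and the supremum are taken over balls of radius comparable to $r$, and $C$ depends only on $X\subset M$.

Put $A=\sup\rho^{n-3/2}|\al|$. By \eqref{lin}, \eqref{ell} and (i) we have
\[
|f|\le\bigl(C\de_0A+O(\ep^{n-1/2})\bigr)\rho^{1/2-n}.
\]
So \eqref{conv} gives $A\le C\de_0A+O(\ep^{n-1/2})$, where $C$ still depends only on $X\subset M$. We fix $\de_0$ with $C\de_0<\frac12$. Then $A\ls\ep^{n-1/2}$, and \eqref{lin} and \eqref{ell} now give
\begin{equation}\label{f}
|f|\ls(\ep/\rho)^{n+1}+\ep^n\rho^{1-n}
\end{equation}
because $2n-1\ge n+1$. We apply \eqref{conv} again, with $p=n+1$ to the first term and $p=n-\frac12$ to the second. Together with \eqref{ell} this proves (I).

\subsection{Blow-up Limits}
We cover $Z$ by finitely many relatively compact subsets of our co-ordinate charts. Near $Z$ the estimate (I) gives only $|s|\ls\ep$. In fact:
\begin{lem}\label{s}
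On $\spt T$, in each of these charts, $|s|\ls\ep^2\ell^2$.
\end{lem}
\begin{proof}
Let $s$ denote one component. It vanishes on the minimal submanifolds $L_\pm$. So $\di_S\nabla s$, as a smooth function on the Grassmann bundle of $m$-planes $S$, vanishes at their tangent planes. By (I) and (iii) we get
\[
|\Delta_Ts|\ls(\ep/\rho)^n .
\]
Within distance $C_0\ep$ of $Z$ this only says that $\Delta_Ts$ is bounded, so no regularity of $T$ is used there.

By monotonicity $\|T\|(B_R)\ls R^m$. Hence $\int_{B_R}|\Delta_Ts|$ is $O(R^m)$ for $R\le\ep$. For $R\ge\ep$ it is $O(\ep^nR^k\ell)$: the part near $Z$ is covered by $O((R/\ep)^k)$ balls of radius $\ep$, and the rest is a graph. In the same way $\int|s|\ls\ep^n$.

The function $h=(s^2+\kappa^2)^{1/2}$ has $\Delta_Th\ge-|\Delta_Ts|$. Applying Lemma \ref{mv} and letting $\kappa\to0$ we get
\[
|s|\ls\ep^n+\ep^2+\ep^n\ell\int_\ep^1R^{1-n}dR\ls\ep^2\ell^2.\qedhere
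\]
\end{proof}

Let $t_j\to t$. A subsequence of $\ep_j^{-1}(T_j-t_j)$ converges to a special Lagrangian cycle in $T_tM$. By (I), Lemma \ref{s} and Proposition \ref{class} the limit is $T_tZ\times\La_t(c)$, with $c$ in a fixed bounded set.

For each $j$ and $t\in Z$ choose $c_j(t)$ so that $T_tZ\times\La_t(c_j(t))$ is nearest to $\ep_j^{-1}(T_j-t)$, in the flat distance on a large fixed ball. Then $t_j\to t$ and $c_j(t_j)\to c$ imply convergence to $T_tZ\times\La_t(c)$. The limits are invariant along $T_tZ$, so
\begin{equation}\label{step}
c_j(t)-c_j(t')=o(1)\quad\text{whenever }\dist(t,t')\le\ep .
\end{equation}

\subsection{Constancy of the Neck Parameter}
We first compute the potential $u$ near the necks. For $n\ge3$ we integrate (I) and get
\begin{equation}\label{u3}
u=\kappa^\pm+O(\ep^nr^{2-n})\quad\text{near }Z^\pm
\end{equation}
for some constants $\kappa^\pm$. For $n=2$ we have:
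\begin{lem}\label{u2}
Let $n=2$. Then $\im c_j(t)$ is constant up to $o(1)$, and
\[
\bar u^\pm(t,3\ep)=\kappa^\pm\mp\ep^2\ell\bigl(\re c_j(t)+o(1)\bigr)
\]
for constants $\kappa^\pm$, which are equal if $L$ is connected.
\end{lem}
\begin{proof}
By \eqref{ell} the re-scaled forms $\al$ converge locally in $C^1$, on $r>2\ep$, to \eqref{conic}. The period of $\al$ around $Z^+$ is therefore $-2\pi\ep^2(\im c_j(t)+o(1))$. It does not depend on $t$, which proves the first statement.

In the same way
\[
\re c_j(t)=\frac{\bar u^+(t,6\ep)-\bar u^+(t,3\ep)}{\ep^2\log2}+o(1).
\]
The $dt$-component of $\al$ is $s$, so $\partial_tu=O(\ep^2\ell^2)$ by Lemma \ref{s}. The quotient above thus has Lipschitz constant $O(\ell^2)$, and
\begin{equation}\label{slow}
\re c_j(t)-\re c_j(t')=o(1)\quad\text{whenever }\dist(t,t')\le\ell^{-3}.
\end{equation}

We now evaluate \eqref{green} at the point of $Z^\pm$ over $t$. Fix $K>4$. By \eqref{f} the region $r\ge K\ep$ contributes $O(\ep^2\ell/K+\ep^2)$.

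Push forward the measure $f\,dy$ from $\{r\le K\ep\}$ to $Z^\pm$. In any blow-up limit $\ut$ becomes, up to a constant, a function on $P_\pm$ equal to $\pm\re c\,\log r$ for $r\ge4$, and $f$ becomes its Laplacian. So the push-forward has density $\pm2\pi\ep^2(\re c_j(t')+o(1))$ at $t'$.

Points with $\dist(t,t')\ge\ell^{-3}$, and points on the other sheet, contribute $O(\ep^2\log\ell)$. Points with $\dist(t,t')\le K\ep$ contribute $O_K(\ep^2)$. In between we use \eqref{slow} and
\[
\int_{\{t'\in Z\,:\,K\ep\le D\le\ell^{-3}\}}\frac{D^{2-m}\,dt'}{(m-2)|S^{m-1}|}=\frac{|S^{m-3}|\,\ell}{(m-2)|S^{m-1}|}+o(\ell)=\frac{\ell}{2\pi}+o(\ell).
\]
Letting $j\to\infty$ and then $K\to\infty$ proves the lemma.
\end{proof}

We can now prove (II). If $c_j\to0$ uniformly we take $c=0$. Otherwise we pass to a subsequence and find $t_j$ with $c_j(t_j)\to c\ne0$. We claim:
\begin{quote}
if $|c_j|\ge|c|/2$ along a minimizing geodesic of $Z$ from $t_j$ to $t_j'$, then $c_j(t_j')\to c$.
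\end{quote}
The claim and \eqref{step} show that for large $j$ there is no first place on such a geodesic where $|c_j|$ falls below $|c|/2$. As $Z$ is connected it follows that $c_j\to c$ uniformly, which is (II).

To prove the claim fix $K\ge3$. By Allard's theorem the part of $T$ over the geodesic with $|\xi|,|\eta|\le K\ep$ is a smooth bundle. Its fibres are $C^1$-close, after re-scaling, to truncated necks $\La_t(c_j(t))$.

In this bundle we form a rectangle. Its two long sides are the graphs of $\al$ over horizontal lifts of the geodesic to $\{r=K\ep\}$, one in each sheet. Its two short sides are arcs across the necks at $t_j$ and $t_j'$. We can choose these arcs of length $O_K(\ep)$ with the rectangle null-homotopic. For $n\ge3$ this is because the fibres are simply connected. For $n=2$ an arc across a conic is determined up to homotopy by a branch of $\log c_j(t)$. As $\im c_j$ is almost constant and $|c_j|\ge|c|/2$, the argument of $c_j$ varies by at most $\pi+o(1)$ along the geodesic.

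As $T$ is Lagrangian the integral of $\la$ around the rectangle is $0$. Write $I$ for the integral over a short side, from the negative sheet to the positive one. Write $u^\pm$ and $q^\pm$ for the values on the long sides. We get
\begin{equation}\label{rect}
\Bigl[\,I+u^--u^++\tfrac12(q^++q^-)\Bigr]_{t_j}^{t_j'}=
\begin{cases}0&\text{if }n\ge3,\\O(\ep^2)&\text{if }n=2,\end{cases}
\end{equation}
where the error for $n=2$ comes from $\be_j$.

For $n\ge3$ Lemma \ref{neck} gives $I=\pm\ep^2(c_j+O(K^{2-n})+o(1))$. By \eqref{u3} and (I) the other terms vary by $O(\ep^2K^{2-n})$. Letting $j\to\infty$ and then $K\to\infty$ proves the claim.

For $n=2$ we take $K=3$. Then $I$, $q^\pm$ and $u^\pm-\bar u^\pm$ are all $O(\ep^2)$. So \eqref{rect} and Lemma \ref{u2} give
\[
2\ep^2\ell\bigl(\re c_j(t_j')-\re c_j(t_j)+o(1)\bigr)=O(\ep^2).
\]
As $\ell\to\infty$ this proves the claim, and so (II).

We turn to (III). For $n=2$ the period is $\bar u^-(t,3\ep)-\bar u^+(t,3\ep)+O(\ep^2)$, and we apply Lemma \ref{u2}. For $n\ge3$ the part of the loop with $r\ge K\ep$ contributes $O(\ep^2K^{2-n})$ by (I), and we apply (II) and Lemma \ref{neck}(c) to the rest.

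Finally we prove (IV). On the Weinstein neighbourhood of $L^+$ let $\varpi$ be the primitive of $\im\Om$ given by the radial homotopy in the cotangent fibres. It vanishes along the zero-section. By Stokes' theorem the integral in (IV) is that of $\varpi$ over the graph of $\al$ on $\{r=3\ep\}$. After re-scaling at $t$ the form $\varpi$ tends to a primitive of $\im\Om|_t$ which is invariant along $T_tZ$. So by (II) the limit in (IV) is the integral over $Z$ of $\psi^m$ times the quantity in Lemma \ref{neck}(b). That is identically zero if $\re c=0$. Otherwise it is continuous and nowhere zero. This completes the proof of Theorem \ref{BU}.

\section{Proof of Theorem \ref{glue}}\label{pr1}
We first write down a Lagrangian submanifold $N(c)$ with small phase, and then deform its phase to $0$. Throughout, $c\in\cK\setminus\{0\}$ is small and $\ep=R|c|^{1/2}$, where $R$ is a large constant.

\subsection{Approximate Solutions}
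Let $n=2$. Near $Z$ we put $N(c)=\{s=0,\ \xi\eta=c\}$, using the flat frames if $\im c\ne0$. By \eqref{conic} and \eqref{beta} this agrees with the graph of
\[
\al=\re c\;d(\pm\chi\log r)+\im c\;\be,
\]
where the sign is that of $Z^\pm$. We use this graph to define $N(c)$ away from $Z$.

Let $n\ge3$. On $\bigcup_t\La_t(c)$ let $F$ be the fibrewise primitive of $\eta\cdot d\xi$ which tends to $0$ along the end $P_+$. Then $dF-\eta\cdot d\xi=s\cdot dt$ for a unique $s$. This lifts the union to a Lagrangian submanifold of $T^*P_+$ on which $\la_+=dF$. Its ends are the graphs of $dF$ and $d(F-q)$. Along the second end $F-q$ tends to $\mp c$, which is {\it independent of $t$}. So both ends have potentials $u=O(\ep^nr^{2-n})$, and we continue them by the graph of $\al=d(\chi u)$.

In both cases $N(c)$ is a compact connected embedded Lagrangian submanifold, homologous to $X$, with $[\al]\in\cH$. We fix $R$ so that it satisfies Condition \ref{close}(i) with $\de_0/2$ in place of $\de_0$.

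For $n=2$ the period of $\la$ on the meridian is $-2\pi\im c$. If $L$ is connected then direct integration gives the period on a crossing loop:
\begin{equation}\label{period}
p(c)=\begin{cases}\re c-\re(c\log c)+C_2\im c&\text{if }n=2,\\ \pm c&\text{if }n\ge3.\end{cases}
\end{equation}
Here $C_2$ is a constant and the branch of $\log c$ is determined by the arc across the neck.

\begin{lem}\label{phase}
The phase of $N(c)$ satisfies $\rho^i|\nabla^i\theta|\ls\ep^n\rho^{1-n}$ for each $i\ge0$.
\end{lem}
\begin{proof}
Away from $Z$ the form $\al$ is $O(\ep^n)$ with all its derivatives. Where $\rho\ls\ep$ the point and tangent plane of $N(c)$ are within $O(\ep)$ of a point $t\in Z$ and a tangent plane of $T_tZ\times\La_t(c)$, which has phase $0$.

In between, say over $L_+$, the phase is a smooth function of $(t,\xi,\al,\nabla\al)$ which vanishes when $\al=0$ and $\nabla\al=0$. It also vanishes if we set $\xi$, $\al$ and $\partial_t\al$ equal to $0$ and keep only the $\xi\xi$-block of $\nabla\al$, because $\La_t(c)$ is special Lagrangian. Hence
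\[
|\theta|\ls|\al|+|\partial_t\al|+r|\nabla\al|\ls\ep^nr^{1-n}
\]
by Lemma \ref{neck}(a). All the quantities used obey the same bounds after applying $\rho\nabla$, which gives the estimates for $i>0$.
\end{proof}

\subsection{Continuity Method}
Re-scaled by $\rho(x)^{-1}$ about any of its points $x$, the submanifold $N(c)$ ranges over a $C^\infty$-precompact family of embedded submanifolds. The usual proof of Weinstein's theorem, by the normal exponential map and Moser's argument, is local and commutes with re-scaling. So it gives a Weinstein neighbourhood of $N(c)$ of radius comparable to $\rho$, with uniform bounds after re-scaling.

For a $1$-form $\ga$ on $N(c)$ put $\|\ga\|=\sup(|\ga|/\rho+|\nabla\ga|)$. For a function $v$ let $\cF(v)$ be the pull-back of $\im\Om$ from the graph of $dv$. It is an $m$-form on $N(c)$ with integral $0$.

Fix $\de_1>0$, independent of $c$, with the following properties. If $\|dv\|\le\de_1$ then the graph of $dv$ is embedded and satisfies Condition \ref{close}(i). Also the symbol of $\cF$ at $v$ is so close to that of the Laplacian that interior estimates apply as in \eqref{ell}.

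\begin{proposition}\label{solve}
For small $c$ there is a function $v$, unique up to a constant, with $\cF(v)=0$ and $\|dv\|\le\de_1$. Moreover $\|dv\|\to0$ as $c\to0$.
\end{proposition}
\begin{proof}
The difference of two solutions satisfies a linear elliptic equation with no zeroth-order term. It is constant by Hopf's maximum principle.

For existence consider, for $\sigma\in[0,1]$,
\begin{equation}\label{cont}
\cF(v)=(1-\sigma)\cF(0),\qquad\|dv\|\le\de_1 .
\end{equation}
Interior estimates bound $\rho^{i-2}|\nabla^iv|$ for all $i\ge1$. So the set of $\sigma$ for which there is a solution is closed, and it contains $0$.

The linearization of $\cF$ at a solution has index $0$, and its kernel consists of the constants. So it maps onto the $m$-forms of integral $0$, and solutions with $\|dv\|<\de_1$ persist for nearby $\sigma$. It suffices therefore to prove that $\|dv_j\|\to0$ for any solutions $v_j$ of \eqref{cont} with parameters $c^{(j)}\to0$ and $\sigma_j\in[0,1]$.

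Let $T_j$ be the graph of $dv_j$. It is Hamiltonian isotopic to $N(c^{(j)})$, so it has the same periods of $\la$ and satisfies Condition \ref{close}(ii). It satisfies (iii) by \eqref{cont}, Lemma \ref{phase} and the interior estimates. Pass to a subsequence such that $c^{(j)}/\ep_j^2\to c'\ne0$ and Theorem \ref{BU} holds for $T_j$ with a constant $c''$. We have $c''\ne0$, because $T_j$ stays at distance comparable to $\ep_j$ from $Z$. We shall show that $c''=c'$.

If $n=2$ the period on the meridian gives $\im c''=\im c'$. If $L$ is connected then (III) and \eqref{period} give $\re c''=\re c'$.

If $L$ is disconnected then $n=2$ and $\re c'=0$. By (IV), applied to $N(c^{(j)})$, the integral there is $o(\ep^2)$. By \eqref{cont} the integral for $T_j$ is $1-\sigma_j$ times this, up to the integral of a phase $O(\ep)$ over a region of area $O(\ep^2)$. So (IV) for $T_j$ gives $\re c''=0$.

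Thus $T_j$ and $N(c^{(j)})$ have the same $C^1$ limits at scale $\ep_j$ along $Z$. Where $r/\ep_j$ is large both are graphs with $|\al|/r+|\nabla\al|$ small, by (I). Hence $\|dv_j\|\to0$.
\end{proof}

We define $G(c)$ to be the graph of $dv$, and $G(0)=X$. The map $G$ is continuous at $c\ne0$ by uniqueness and the interior estimates. It is continuous at $0$ because $G(c)$ tends to $X$ smoothly away from $Z$, and by monotonicity no area concentrates on $Z$.

It remains to prove that $G$ is injective near $0$. For $n\ge3$ the period \eqref{period} recovers $c$ from $G(c)$. For $n=2$ suppose that $G(c)=G(\tilde c)$ along a sequence with $c\ne\tilde c$ and both tending to $0$. Blowing up along $Z$, and using $\|dv\|\to0$, we get $\tilde c/c\to1$. The meridian gives $\im c=\im\tilde c$, which is a contradiction if $L$ is disconnected. Otherwise we also have $p(c)=p(\tilde c)$ with the same branch of the logarithm. But $\partial p/\partial\re c=-\log|c|>0$, so again $c=\tilde c$. This completes the proof of Theorem \ref{glue}.

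\section{Proof of Theorem \ref{main}}\label{pr2}
By Allard's theorem every $T\in\cV$ near $X$ is, away from $Z$, the graph of a closed $1$-form $\al$. Let $\cV_\cH$ be the set of those $T$ with $[\al]\in\cH$. If $b_1(L)=0$ this is a whole neighbourhood of $X$ in $\cV$. So Theorem \ref{main} is a special case of:
\begin{thm}\label{slice}
$G$ is a homeomorphism of $\cK_\tau$ onto a neighbourhood of $X$ in $\cV_\cH$.
\end{thm}
\begin{proof}
As $\cK_\tau$ is compact we need only show that, if $T_j\in\cV_\cH\setminus\{X\}$ tends to $X$, then a subsequence lies in the image of $G$. We proceed in two steps.

\subsubsection*{First Step}
We find the size of the neck. Each fixed small $\ep$ satisfies Condition \ref{close} for $T_j$ with $j$ large. For a fixed $j$ it cannot hold with arbitrarily small $\ep$, since (I) would then give $\al=0$ and $T_j=X$. So we can choose $\ep_j\to0$ such that Condition \ref{close} holds with $\ep_j$ but fails with $\ep_j/2$. Let $c$ be given by Theorem \ref{BU}.

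We claim that $c\ne0$. Otherwise every blow-up limit along $Z$ is the pair of planes. By Allard's theorem $\al$ then extends to $\{r\ge\ep_j/2\}$, with $|\al|/r+|\nabla\al|=o(1)$ on the new part, and the rest of $T_j$ lies within distance $C_0\ep_j/2$ of $Z$. This contradicts the choice of $\ep_j$.

Hence $T_j$ is non-singular and diffeomorphic to $N$. If $n\ge3$ we must have $\nu\in\{1,n-1\}$. If $L$ is disconnected then (IV) gives $\re c=0$, as $T_j$ is special Lagrangian.

If $n=2$ write $-2\pi b_j$ for the period of the closed form $\la|_{T_j}$ on the meridian, so that $b_j/\ep_j^2\to\im c$. If the meridian vanishes in $H_1(N;\R)$ then $b_j=0$. In any case $[\al]=b_j[\be]$, because both classes lie in $\cH$ and have the same periods around $Z^\pm$. If $n\ge3$ put $b_j=0$.

In all cases we have shown that $c\in\cK$ and $ib_j\in\cK$.

\subsubsection*{Second Step}
We match the periods exactly. By (I) and (II) there is $\kappa>0$ with the following property. For large $j$ and every $c'\in\cK$ with $|c'/\ep_j^2-c|\le2\kappa$, the submanifold $T_j$ is the graph over $N(c')$ of a closed $1$-form $\ga$ with $\|\ga\|\le\de_1$.

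The class $[\ga]$ is the difference of the classes of $\la$ on $T_j$ and on $N(c')$. We take $\im c'=b_j$, so that $[\ga]$ restricts to zero in $H^1(L';\R)$. By the Mayer--Vietoris sequence the kernel of $H^1(N;\R)\to H^1(L';\R)$ is zero if $L$ is disconnected. In that case we take $c'=ib_j$, and $\ga$ is exact.

If $L$ is connected the kernel is one-dimensional and is detected by a crossing loop. Put $\re c'=\ep_j^2(\re c+x)$ with $|x|\le\kappa$. By (III) and \eqref{period} the period of $\ga$ on that loop is a non-zero multiple, independent of $x$, of $x+o(1)$. It depends continuously on $x$. So it vanishes for some $x$, and then $\ga$ is exact.

Thus $T_j$ is the graph of $dv$ with $\cF(v)=0$ and $\|dv\|\le\de_1$. By the uniqueness in Proposition \ref{solve} we have $T_j=G(c')$.
\end{proof}

\section{Proof of Theorem \ref{ex}}\label{pr3}
The Ricci-flat metric on \eqref{fermat} is unique in its K\"ahler class. So it is invariant under complex conjugation, under multiplication of any co-ordinate by $\zeta$, and under the exchange of $z_1$ and $z_2$. With the usual choice of phase the real locus $Q_+$ is special Lagrangian. The map $(z_1,z_2)\mapsto(\zeta z_1,\zeta^{-1}z_2)$ preserves $\Om$, so $Q_-$ is special Lagrangian too.

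If $m$ is even then $Q_+$ lies in the chart $z_0=1$, and radial projection identifies it with $S^m$. If $m$ is odd then projection from the point $[-1:0:0:1:\cdots:1]$ is a homeomorphism $Q_+\to\R P^m$, as the defining polynomial is strictly monotone along the fibres. It is a diffeomorphism near $\{z_1=z_2=0\}$. In both cases $L=Q_+\sqcup Q_-$ has $b_1(L)=0$.

Neither $\zeta$ nor $\zeta^2$ is real. It follows that $Z=Q_+\cap Q_-$ is $Q_+\cap\{z_1=z_2=0\}$. This corresponds to a linear $S^{m-2}$, or to a linear $\R P^{m-2}$ of odd dimension, so it is connected and orientable.

At $t\in Z$ the space $E_t$ is the normal space to $\{z_1=z_2=0\}$. By the symmetries above its metric is a multiple of the standard one in the co-ordinates $(z_1,z_2)$. We have
\[
P_+=\{(x_1,x_2)\},\qquad P_-=\{(\zeta y_1,\zeta^{-1}y_2)\},\qquad x,y\in\R^2 .
\]
So the intersection is clean, with $n=2$, and $\om$ pairs $P_+$ with $P_-$ by a non-zero multiple of $x_1y_1-x_2y_2$. The two circle bundles are therefore glued by $y=\pm(x_1,-x_2)$, which extends to a reflection of $S^m$ or $\R P^m$.

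Hence $N$ is homeomorphic to the double of the complement of a tubular neighbourhood of $Z$ in $Q_+$. That complement is an orientable disc bundle over a circle, so $N$ is homeomorphic to $S^1\times S^{m-1}$. The function $[x_1:x_2]$ on the two halves gives a map $N\to\R P^1$ which has degree $\pm2$ on the meridian. So the meridian is non-zero in $H_1(N;\R)$. As $L$ is disconnected we get $\cK=i\R$, and Theorem \ref{ex} follows from Theorems \ref{glue} and \ref{main}.

\begin{thebibliography}{99}
\bibitem{A} W.~K.~Allard, On the first variation of a varifold, Ann. of Math. 95 (1972), 417--491.
\bibitem{BDLR} I.~Brunner, M.~R.~Douglas, A.~Lawrence and C.~R\"omelsberger, D-branes on the quintic, hep-th/9906200.
\bibitem{B} A.~Butscher, Regularizing a singular special Lagrangian variety, Comm. Anal. Geom. 12 (2004), 733--791.
\bibitem{CQZ} S.-C.~Chang, H.~Qiu and L.~Zhang, Lawlor neck blow-ups for rational Lagrangian mean curvature flow in $\C^n$, arXiv:2612.09478.
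\bibitem{CL} T.~C.~Collins and Y.~Li, Uniqueness of some cylindrical tangent cones to special Lagrangians, arXiv:2208.02736.
\bibitem{D} S.~K.~Donaldson, An application of gauge theory to four-dimensional topology, J. Differential Geom. 18 (1983), 279--315.
\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.
\bibitem{HL} R.~Harvey and H.~B.~Lawson, Calibrated geometries, Acta Math. 148 (1982), 47--157.
\bibitem{I} Y.~Imagi, Surjectivity of a gluing construction in special Lagrangian geometry, Comm. Anal. Geom. 25 (2017).
\bibitem{IJO} Y.~Imagi, D.~Joyce and J.~Oliveira dos Santos, Uniqueness results for special Lagrangians and Lagrangian mean curvature flow expanders in $\C^m$, Duke Math. J. 165 (2016), 847--933.
\bibitem{J} D.~Joyce, Special Lagrangian submanifolds with isolated conical singularities. V. Survey and applications, J. Differential Geom. 63 (2003), 279--347.
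\bibitem{K} J.~R.~King, The currents defined by analytic varieties, Acta Math. 127 (1971), 185--220.
\bibitem{La} G.~Lawlor, The angle criterion, Invent. Math. 95 (1989), 437--446.
\bibitem{DL} D.~A.~Lee, Connected sums of special Lagrangian submanifolds, Comm. Anal. Geom. 12 (2004), 553--579.
\bibitem{YL} Y.-I.~Lee, Embedded special Lagrangian submanifolds in Calabi--Yau manifolds, Comm. Anal. Geom. 11 (2003), 391--423.
\bibitem{LW} X.~Li and Z.~Wang, Stationary integral cycles asymptotic to a pair of transverse oriented $n$-planes at infinity, arXiv:2611.14410.
\bibitem{Li} Y.~Li, Uniqueness of tangent cones with immersed special Legendrian links, arXiv:2610.10790.
\bibitem{MW} C.~Y.~Mak and W.~Wu, Dehn twist exact sequences through Lagrangian cobordism, Compos. Math. 154 (2018), 2485--2533.
\bibitem{M} R.~C.~McLean, Deformations of calibrated submanifolds, Comm. Anal. Geom. 6 (1998), 705--747.
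\bibitem{P} M.~Po\'zniak, Floer homology, Novikov rings and clean intersections, Amer. Math. Soc. Transl. Ser. 2, 196 (1999), 119--181.
\bibitem{Sa} S.~Salur, A gluing theorem for special Lagrangian submanifolds, math/0108182; On constructing special Lagrangian submanifolds by gluing, math/0201217.
\bibitem{S} L.~Simon, Lectures on Geometric Measure Theory, Australian National University, 1983.
\bibitem{Y} G.~Ye, Special Lagrangians with cylindrical tangent cones, arXiv:2604.21114.
\end{thebibliography}
\end{document}
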